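\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\fe}{\mathfrak e}
\newcommand{\im}{{\rm i}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{{\bf Modes and quasimodes of perturbed anharmonic oscillators and KAM systems in dimension two}}
\author{Claude}
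\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that eigenfunctions of near integrable systems in dimension two concentrate on invariant tori, without averaging over a parameter. For the radial anharmonic oscillator perturbed by any lower order potential, a density one set of eigenfunctions is approximated to all orders by quasimodes living on one torus and on its time reversal. The same holds with density close to one for every small perturbation of the principal part. On a closed surface, a family of KAM tori satisfying an explicit open condition rules out quantum ergodicity for every eigenbasis. The condition holds for an open dense set of the metrics having an elliptic closed geodesic. The proof combines a quantum normal form with the determinant method of Bombieri and Pila.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the high energy eigenfunctions of near integrable quantum systems with two degrees of freedom. The basic example is
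\begin{align}
\label{H}
&H:=H_0+Q(x)+V(x)\ ,\quad x\in\R^2\ ,\\
&H_0:=-\frac12\Delta+\frac{\|x\|^{2\ell}}{2\ell}\ ,\quad \ell\in\N\ ,\quad\ell\geq2\ ,
\end{align}
where $Q$ is a small potential, homogeneous of degree $2\ell$, and $V$ is any potential of slower growth.

Bambusi, Langella and Rouveyrol \cite{BLR} considered the case $Q=0$, with perturbations in a pseudodifferential class containing the polynomials of degree less than $2\ell$. For a density one set of quantum numbers they obtained an eigenvalue with a full Bohr--Sommerfeld expansion (see also \cite{BL}). Their argument produces \emph{quasimodes}, as do the constructions of \cite{Laz,CdV,Pop} for KAM systems. A quasimode locates an eigenvalue, but it need not resemble an eigenfunction \cite{Arn}: if many approximate eigenvalues nearly coincide, the eigenfunctions may spread over many tori. Percival \cite{Per} conjectured that the regular part of phase space does carry its share of the true eigenfunctions. The obstacle to a proof is that one has to bound from below the spacings between eigenvalues of a given operator.

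Here we obtain such bounds, and we deduce the following.
\begin{itemize}
\item[(1)] For \emph{every} small $Q$ and \emph{every} $V$, most eigenvalues of \eqref{H} form doublets which are polynomially far from the rest of the spectrum. The corresponding eigenfunctions are, to all orders, combinations of one quasimode and its complex conjugate. If $Q=0$ the statement on eigenfunctions holds with density one.
\item[(2)] On a closed surface, consider a family of KAM tori whose energy curve in action variables satisfies an explicit finite jet condition. Then every eigenbasis contains a set of positive density of eigenfunctions with positive mass on single tori. No smallness is assumed.
\item[(3)] Among the metrics with an elliptic closed geodesic, an open dense set admits no quantum ergodic eigenbasis.
\end{itemize}

The new ingredient is arithmetic. The approximate eigenvalues are the values of a smooth function $G$ on a lattice of mesh $h$. We show that, under an open condition on $G$, all but $O(h^{-2+1/20})$ of these $\simeq h^{-2}$ values are at distance more than $h^N$ from all the others (Theorem \ref{separation}). The essential part of the condition is that the level curves of $G$ are not algebraic of low degree. For $H_0$ we verify it by finding a logarithmic singularity of the radial action at a complex value of the angular momentum.

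The closest earlier results are due to Gomes and to Gomes and Hassell. They concern one parameter families of perturbations of an integrable Hamiltonian, and hold for almost every value of the parameter. Gomes \cite{Gom} proved, in any dimension, that quantum ergodicity fails. Gomes and Hassell \cite{GH} proved, on surfaces, that almost every KAM torus receives positive mass from some semiclassical measure. As in Hassell's work on the stadium \cite{Has}, clusters of eigenvalues are broken by moving the parameter, so these theorems do not apply to a prescribed system. To our knowledge, concentration on KAM tori, and even the failure of quantum ergodicity, was not known for any open set of such systems. The passage from small clusters to concentration goes back to \cite{Zel04,Has,GH}, and we use it in the same way.

On the arithmetic side, the first step of our count is the determinant method of Bombieri and Pila \cite{BP}. The idea of repeating the analysis on the resulting algebraic sets comes from \cite{Pil,PW}, and points close to a definable set were treated in \cite{Hab}. We need an estimate which is stable under arbitrary smooth perturbations of $G$, and we prove it directly. For flat tori and boxes, where $G$ is a quadratic form, much finer information on spacings is available under Diophantine conditions; see \cite{KMW} and the references there.

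\section{Main results}

\subsection{KAM families}

Let $X$ be $\R^2$ or a closed surface, let $\T^2=\R^2/2\pi\Z^2$, and let $p$ be a smooth function on an open subset of $T^*X$.

\begin{definition}\label{family}
A \emph{KAM family} for $p$ consists of a bounded convex open set $U\subset\R^2$, an embedding $\chi:\T^2\times U\to T^*X$, a function $K\in C^\infty(\overline U)$ and a nonempty compact set $\cK\subset U$, such that
\begin{itemize}
\item[(i)] $\chi^*(\xi\cdot dx)-I\cdot d\theta$ is exact;
\item[(ii)] every neighborhood of a point of $\cK$ meets $\cK$ in a set of positive measure;
\item[(iii)] $p(\chi(\theta,I))=K(I)$ for $I\in\cK$;
\item[(iv)] for some $\gamma,\tau_0>0$ one has $|\nabla K(I)\cdot n|\geq\gamma|n|^{-\tau_0}$ for all $I\in\cK$ and $n\in\Z^2\setminus\{0\}$.
\end{itemize}
We write $\Lambda_I:=\chi(\T^2\times\{I\})$, and we denote by $\int_{\Lambda_I}b$ the average of $b\circ\chi(\cdot,I)$.
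\end{definition}

We call a function \emph{flat} at a point if it vanishes there to infinite order.

\begin{remark}\label{flat}
If a smooth function vanishes on $\cK$, its gradient vanishes almost everywhere on $\cK$, and so everywhere on $\cK$ by (ii). By iteration the function is flat on $\cK$. In particular $p\circ\chi-K$ is flat on $\T^2\times\cK$. Hence for $I\in\cK$ the torus $\Lambda_I$ is invariant, with frequency $\nabla K(I)$.
\end{remark}

\subsection{Anharmonic oscillators}

In \eqref{H} we assume that $Q$ and $V$ are real, that $Q\in C^\infty(\R^2\setminus\{0\})$ is homogeneous of degree $2\ell$, and that for some $m<2\ell$
\begin{equation}\label{V}
|\partial^\alpha V(x)|\leq C_\alpha(1+\|x\|)^{m-|\alpha|}\ ,\quad\forall\alpha\in\N^2\ .
\end{equation}
Put $h_0:=\|\xi\|^2/2+\|x\|^{2\ell}/2\ell$ and $p:=h_0+Q$. Let $\lambda_1\leq\lambda_2\leq\dots$ be the eigenvalues of $H$, and let $\{\psi_j\}$ be any orthonormal basis of eigenfunctions. For $b\in C_c^\infty(\R^4)$ and $j$ large define, using the Weyl quantization,
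$$
\cW_j(b):=\big\langle \Op^w\big(b(\lambda_j^{-1/2\ell}x,\lambda_j^{-1/2}\xi)\big)\psi_j,\psi_j\big\rangle\ .
$$
If $\Lambda$ is a torus, $\Lambda'$ denotes its image under $(x,\xi)\mapsto(x,-\xi)$.

\begin{theorem}\label{main}
For every $\eta>0$ there exist $s,N\in\N$ and $\varepsilon>0$ with the following property. If $\|Q\|_{C^s(S^1)}\leq\varepsilon$ and $V$ fulfills \eqref{V}, then there is a set $J\subset\N$ of lower density at least $1-\eta$, which is a disjoint union of pairs $\{j,j+1\}$ such that:
\begin{enumerate}
\item $\lambda_{j+1}-\lambda_j=O(\lambda_j^{-\infty})$, and all the other eigenvalues are at distance at least $\lambda_j^{-N}$ from $\lambda_j$ and $\lambda_{j+1}$;
\item $\psi_j$ and $\psi_{j+1}$ are at $L^2$ distance $O(\lambda_j^{-\infty})$ from the span of $u_j$ and $\overline{u_j}$, where $u_j$ is a quasimode (constructed in Lemma \ref{nf}) attached to one Diophantine invariant torus $\Lambda_j\subset\{p=1\}$;
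\item for $i\in\{j,j+1\}$ there is $\alpha_i\in[0,1]$, equal to $1/2$ if $\psi_i$ is real, such that for every $b\in C_c^\infty(\R^4)$
$$
\cW_i(b)-\alpha_i\int_{\Lambda_j}b-(1-\alpha_i)\int_{\Lambda_j'}b\longrightarrow0\qquad\text{as }j\to\infty\ .
$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{lower}
Let $Q=0$, and let $V$ fulfill \eqref{V}. There is a set of density one, made of disjoint pairs $\{j,j+1\}$, on which items 2 and 3 hold, $\lambda_{j+1}-\lambda_j=O(\lambda_j^{-\infty})$, and the eigenvalues have multiplicity at most two.
\end{corollary}

\begin{remark}
Theorem \ref{main} applies to the coupled quartic oscillator $-\frac12\Delta+\frac14\|x\|^4+\epsilon x_1^2x_2^2$ for all small $\epsilon$, and one may add any real polynomial of degree at most three. Coupled quartic oscillators are a standard model of mixed phase space \cite{BTU}.
\end{remark}

\subsection{Surfaces}

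Let $(X,g)$ be a smooth closed surface and $p=|\xi|_g^2$. Let $\{\psi_j\}$ be an orthonormal basis of eigenfunctions of $-\Delta_g$, ordered by increasing eigenvalue. A \emph{semiclassical measure} is a measure on $S^*X$ which is the limit of $b\mapsto\langle\Op(b)\psi_j,\psi_j\rangle$ along a subsequence. The basis is \emph{quantum ergodic} if a subsequence of density one converges to the Liouville measure. We identify each torus $\Lambda_I$ with its radial projection on $S^*X$.

Consider a KAM family for $p$. By (i), the time average of $\xi\cdot\dot x=2p$ on $\Lambda_I$ equals $I\cdot\nabla K(I)$. Thus
\begin{equation}\label{euler}
I\cdot\nabla K(I)=2K(I)>0\ ,\quad I\in\cK\ ,
\end{equation}
and at the points of $\cK$ the level curves of $K$ are transversal to the rays from the origin. A curve with this property can be parametrized so that $\det(\Gamma,\Gamma')=1$, and then $\Gamma''=-q\Gamma$ for a scalar function $q$. \textbf{Throughout the paper $d:=10^6$}; the value has not been optimized.

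\begin{definition}\label{nonar}
The curve $\Gamma=(\Gamma_1,\Gamma_2)$ is \emph{nonarithmetic} at a point if none of the following three quantities vanishes there: $q$; the derivative of $\cJ:=(q')^2/q^3$; the Wronskian of the functions $\Gamma_1^i\Gamma_2^j$, $i+j\leq d$.
\end{definition}

This is an open condition on a jet of $\Gamma$ of some fixed order $k_0$, and it is invariant under $GL_2(\R)$. Denote by $\cK^*$ the set of the points $I\in\cK$ at which the level curve of $K$ through $I$ is nonarithmetic.

\begin{theorem}\label{surf}
Assume that the geodesic flow has a KAM family with $\cK^*\neq\emptyset$. Then for every orthonormal basis of eigenfunctions:
\begin{enumerate}
\item there exist $c>0$ and a set $J\subset\N$ of positive lower density such that every semiclassical measure of a subsequence of $J$ gives mass at least $c$ to one torus $\Lambda_I$; in particular the basis is not quantum ergodic;
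\item for almost every $I\in\cK^*$ there is a semiclassical measure giving positive mass to $\Lambda_I$.
\end{enumerate}
\end{theorem}

A closed geodesic is \emph{elliptic} if its linearized Poincar\'e map has nonreal eigenvalues. The set $\mathcal E$ of the metrics on $X$ having such a geodesic is open in the $C^\infty$ topology.

\begin{corollary}\label{open}
The conclusions of Theorem \ref{surf} hold for all the metrics in an open dense subset of $\mathcal E$.
\end{corollary}

\begin{remark}
Some arithmetic assumption is needed in order to separate the eigenvalues. The square torus has KAM families, whose level curves are circles, and most of its eigenvalues have large multiplicity. We also point out two limitations. First, we do not exclude that eigenvalues coming from the complement of the KAM tori lie very close to the regular ones. This is why Theorem \ref{surf} gives positive mass and not full mass. Second, we prove nothing in dimension larger than two.
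\end{remark}

\section{Scheme of the proof}

After a rescaling one has a semiclassical operator $P_h$, and a bounded energy interval contains $O(h^{-2})$ eigenvalues. A normal form (Section \ref{sec.nf}) gives about $|\cK|h^{-2}$ quasimodes with error $O(h^\infty)$. Their approximate eigenvalues are $G(I)$, where $I$ runs over a lattice of mesh $h$ and $G$ is a small smooth perturbation of $K$.

Suppose that the intervals of length $h^N$ centered at these values are disjoint. Then on average each interval contains a bounded number of eigenvalues, so a typical quasimode has a large overlap with one eigenfunction. If the KAM tori fill most of phase space, then most intervals contain only the eigenvalues produced by the quasimodes, and these quasimodes are modes.

It is therefore enough to count the lattice solutions of
\begin{equation}\label{coinc}
|G(x)-G(y)|\leq h^N\ ,\quad x\neq y\ .
\end{equation}
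This is done in Section \ref{sec.count}. We restrict $x$ to a lattice line, so that \eqref{coinc} describes a thin neighborhood of a surface in $\R^3$. The determinant method puts the solutions on a few algebraic surfaces. Since the level curves of $G$ are not algebraic, the solutions then lie near a few curves. A curve can be close to many lattice points only if many of them are collinear. Finally, a long collinear run of solutions would give a symmetry of $G$. The conditions needed for the second and the last of these steps are introduced in the next section.

\section{Properties of the action Hamiltonians}\label{sec.rigid}

\subsection{Rigid functions}

Let $e$ be one of the vectors $(1,0)$, $(0,1)$. For a function $G$ on an open subset of $\R^2$, let $Y_G:=\partial_1G\,\partial_2-\partial_2G\,\partial_1$. This vector field is tangent to the level curves of $G$. For a polynomial $P$, let $\|P\|$ be the largest modulus of its coefficients.

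\begin{definition}
A smooth function $G$ on a bounded convex open set $U$ is \emph{$(k,c)$-rigid} if the following two conditions hold.
\begin{itemize}
\item[(R1)] For all $y\in U$ and all polynomials $P$ of degree at most $d$,
$$
|\nabla G(y)|\geq c\ ,\qquad\max_{0\leq j\leq k}|Y_G^jP(y)|\geq c\|P\|\ .
$$
\item[(R2)] For all $x,y\in U$ and all unit vectors $(\tau,w)\in\R\times\R^2$,
$$
\max_{0\leq j\leq k}\Big|\frac{d^j}{dt^j}\big[G(x+t\tau e)-G(y+tw)\big]_{t=0}\Big|\geq c\big(|x-y|+|w-\tau e|\big)\ .
$$
\end{itemize}
\end{definition}

\begin{lemma}\label{criterion}
Let $F$ be smooth near a compact convex set $\cC$, possibly a point. Assume that for all $x,y\in\cC$:
\begin{itemize}
\item[(a)] $\nabla F(y)\neq0$, and no nonzero polynomial of degree at most $d$, restricted to the level curve through $y$, is flat at $y$;
\item[(b)] if $(\tau,w)\neq0$ and $F(x+t\tau e)-F(y+tw)$ is flat at $t=0$, then $x=y$ and $w=\tau e$;
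\item[(c)] if $\nabla F(x+te)\cdot(v_0+tv_1)$ is flat at $t=0$, then $v_0=v_1=0$.
\end{itemize}
Then there are $k$, $c>0$ and a convex neighborhood $U$ of $\cC$ such that every $G$ which is sufficiently close to $F$ in $C^{k+2}(U)$ is $(k,c)$-rigid.
\end{lemma}

\begin{proof}
Consider first $F$ itself. Condition (R1) follows from (a), by compactness of $\cC\times\{\|P\|=1\}$.

Let $D_k(x,y,\tau,w)\in\R^{k+1}$ be the vector of the derivatives in (R2). It vanishes on the set $\Delta:=\{x=y,\ w=\tau e\}$, where $|\tau|=1/\sqrt2$. At a point of $\Delta$, the kernels of the differentials of $D_k$ with respect to $(y,w)$ decrease with $k$, and by (c) their intersection is trivial. So the differential is injective for $k$ large, and by compactness one $k$ works at all these points. This gives (R2) near $\Delta$. Outside a neighborhood of $\Delta$ it follows from (b) and compactness, after increasing $k$. Both estimates remain valid for $x,y$ in a small neighborhood $U$ of $\cC$.

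Condition (R1) is clearly stable under small perturbations. Replacing $F$ by $G$ changes $D_k$ by at most $C\|G-F\|_{C^{k+1}}(|x-y|+|w-\tau e|)$, so (R2) is stable too.
\end{proof}

\begin{remark}\label{homog}
Let $F$ be homogeneous, and suppose that $e$ is not parallel to $x$. In (b), for $\tau\neq0$, define a linear map $A$ by $Ax=y$, $A\tau e=w$. By homogeneity, the assumption in (b) says that $F\circ A-F$ is flat at $x$. Similarly, define $B$ by $Bx=v_0$, $Be=v_1$. The assumption in (c) says that $z\mapsto\nabla F(z)\cdot Bz$ is flat at $x$.

If $\tau=0$, or if $A$ is singular, the assumption in (b) gives a line having contact of infinite order with a level curve. This is excluded by (a). So it is enough to show that $A$, assumed invertible, is the identity, and that $B=0$.
\end{remark}

\subsection{The anharmonic oscillator}

We use the action variables of \cite[Section 4]{BLR}. In the region where the angular momentum $L$ is positive and the orbit is not circular, they are the radial action $I_1$ and $I_2=L$. They range over the open quadrant $\Pi:=(0,\infty)^2$, and there are global action angle coordinates $\chi_0$, defined on $\T^2\times\Pi$, which fulfill Definition \ref{family}(i). One has $h_0\circ\chi_0=F(I)$, where $F$ is analytic and homogeneous of degree $2\ell/(\ell+1)$. The curve $\Gamma:=\{F=1\}$ is the graph
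\begin{equation}\label{f}
I_1=f(L):=\frac1\pi\int_{r_m}^{r_M}\sqrt{2-\frac{L^2}{r^2}-\frac{r^{2\ell}}{\ell}}\,dr\ ,\quad0<L<L_0:=\Big(\frac{2\ell}{\ell+1}\Big)^{\frac{\ell+1}{2\ell}},
\end{equation}
where $r_m<r_M$ are the positive zeros of the radicand.

\begin{lemma}\label{transc}
No arc of $\Gamma$ lies on an algebraic curve. The only invertible linear map sending an arc of $\Gamma$ to an arc of $\Gamma$ is the identity.
\end{lemma}

The proof is given in Appendix \ref{app.a}.

\begin{corollary}\label{anrigid}
$F$ fulfills (a), (b), (c) on every compact convex subset of $\Pi$.
\end{corollary}

\begin{proof}
A flat analytic function vanishes identically. So (a) follows from the first statement of Lemma \ref{transc}, and (b) follows from the second one and Remark \ref{homog}. In (c) one gets $F\circ e^{sB}=F$ near $x$ for small $s$, whence $B=0$.
\end{proof}

\subsection{Geodesic flows}

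\begin{lemma}\label{georigid}
Consider a KAM family of a geodesic flow, and let $I^0\in\cK^*$. Choose $e$ not parallel to $I^0$. Then $K$ fulfills (a), (b), (c) with $\cC=\{I^0\}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the level curve of $K$ through $I^0=\Gamma(0)$. Let $F$ be the function, homogeneous of degree two, which equals $K(I^0)$ on $\Gamma$. By \eqref{euler} and Remark \ref{flat}, $K-F$ is flat at $I^0$. Hence we may replace $K$ by $F$. Property (a) holds because the Wronskian does not vanish. In the rest of the proof, identities are understood between Taylor series at $s=0$.

Let $A$ be as in Remark \ref{homog}, and put $a:=\det A$. The normalized parametrization of the curve $A\Gamma$ is $A\Gamma(s/a)$, and its invariant $\cJ$ is $\cJ(s/a)$. Since $AI^0=I^0$ and $F\circ A-F$ is flat at $I^0$, we have $A\Gamma(s/a)=\Gamma(s)$. Therefore $\cJ(s/a)=\cJ(s)$, and $\cJ'(0)\neq0$ gives $a=1$. Then $A$ fixes $\Gamma(0)$ and $\Gamma'(0)$, so it is the identity.

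Let $B$ be as in Remark \ref{homog}. Then $B\Gamma=\varphi\Gamma'$ for some series $\varphi$. Differentiating twice and using $\Gamma''=-q\Gamma$, we find $\varphi''=0$ and $\varphi q'=-2\varphi'q$. It follows that $\varphi q''=-3\varphi'q'$, and then $\varphi\cJ'=0$. Thus $\varphi=0$, so $B\Gamma=B\Gamma'=0$ and $B=0$.
\end{proof}

\section{The normal form lemma}\label{sec.nf}

The material of this section is essentially standard \cite{CdV,Pop,BLR}. We give the construction because we need one smooth function $G$ describing all the approximate eigenvalues, also in the presence of a perturbation of fractional order.

Fix a KAM family for $p$. Let $P_h$ be a self-adjoint semiclassical differential operator on $X$. We assume that, near the projection on $X$ of the image of $\chi$, its symbol is $p+h^{\fe}v_h$, where $0<\fe\leq1$ and $v_h$ is bounded in $C^\infty$.

For $\kappa\in\R^2$, let $\cH$ be the $L^2$ space on $\T^2$ with Floquet conditions $u(\theta+2\pi n)=e^{2\pi\im\kappa\cdot n}u(\theta)$. It has the orthonormal basis $e_I:=(2\pi)^{-1}e^{\im I\cdot\theta/h}$, $I\in h(\Z^2+\kappa)$. The Weyl quantization acts by
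\begin{equation}\label{weyl}
\Op_h(b)e_I=\sum_{n\in\Z^2}\hat b(n,I+hn/2)\,e_{I+hn}\ .
\end{equation}

We use the following quantization of $\chi$ (see \cite{CdV,Pop,HS}). Let $\cK\subset U_1\Subset U$, with $U_1$ open. There exist $\kappa\in\frac14\Z^2$, determined by the Maslov class, and a semiclassical Fourier integral operator $T:\cH\to L^2(X)$ associated with $\chi$, with the following properties, valid microlocally on $\T^2\times U_1$ and modulo $O(h^\infty)$. First, $T^*T=1$. Second, for every semiclassical pseudodifferential operator $A$ with symbol $b$ one has $AT=T\Op_h(\tilde b)$, where $\tilde b=b\circ\chi+O(h)$ in $C^\infty$; if $A$ is self-adjoint, $\tilde b$ can be taken real.

Define
$$
\cI_h:=\{I\in h(\Z^2+\kappa)\ :\ \dist(I,\cK)\leq h\}\ .
$$
The squares of side $h$ centered at the points of $\cI_h$ cover $\cK$ and lie in its $2h$-neighborhood. Hence
\begin{equation}\label{number}
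h^2\,\#\cI_h\longrightarrow|\cK|\ .
\end{equation}

\begin{lemma}[Normal form]\label{nf}
There exist real functions $G_h$, with $G_h-K=O(h^\fe)$ in $C^D(U)$ for every $D$, and unit vectors $u_I\in L^2(X)$, $I\in\cI_h$, microlocalized in $\chi(\T^2\times U_1)$, such that, uniformly in $I$,
\begin{gather}
\label{quasi}
\|(P_h-G_h(I))u_I\|=O(h^\infty)\ ,\\
\label{meas}
\langle Au_I,u_I\rangle=\int_{\Lambda_I}b+O(h^\fe)
\end{gather}
for every semiclassical pseudodifferential operator $A$ with symbol $b$.
\end{lemma}

\begin{proof}
Call a family of real symbols on $\T^2\times\R^2$ \emph{bounded} if all its derivatives are bounded uniformly in $h$. Call it \emph{negligible} if it is also flat on $\T^2\times\cK$. We extend $K$ to a bounded symbol. By Remark \ref{flat}, microlocally on $\T^2\times U_1$ one has $P_hT=T\tilde P$, where
$$
\tilde P=\Op_h(K+r_1+h^\fe v_1)\ ,
$$
with $r_1$ negligible and $v_1$ bounded. We construct unitary operators $W_j$ such that
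\begin{equation}\label{step}
W_j^*\tilde PW_j=\Op_h\big(G_j(I)+r_j+h^{j\fe}v_j\big)+O(h^\infty)\ ,
\end{equation}
with $r_j$ negligible, $v_j$ bounded and $G_j=K+O(h^\fe)$. We start from $W_1=1$, $G_1=K$.

Let $\zeta\in C_c^\infty(U_1)$ be equal to 1 near $\cK$. Let $\beta\in C_c^\infty(-\frac12,\frac12)$ be even and equal to 1 near 0. Put $\omega:=\nabla K$ and
$$
g:=\zeta(I)\sum_{n\neq0}\frac{\hat v_j(n,I)}{\im\,\omega\cdot n}\Big(1-\beta\big(\gamma^{-1}|n|^{\tau_0}\omega\cdot n\big)\Big)e^{\im n\cdot\theta}\ .
$$
Each derivative costs a power of $|n|$, while $\hat v_j$ decays faster than any power. So $g$ is a bounded symbol. By Definition \ref{family}(iv), every Fourier coefficient of
$$
v_j-\zeta\hat v_j(0,\cdot)-\omega\cdot\partial_\theta g
$$
vanishes near $\cK$. Hence this symbol is negligible.

Set $S:=h^{j\fe}\Op_h(g)$ and $W_{j+1}:=W_je^{-\im S/h}$. Each commutator with $\im S/h$ gains a factor $h^{j\fe}$. Since $e^{\im tS/h}$ is unitary, Taylor's formula shows that the Lie series of the conjugated operator is an asymptotic expansion in operator norm. The first commutator has symbol
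$$
-h^{j\fe}\omega\cdot\partial_\theta g+(\text{negligible})+O(h^{(j+1)\fe})\ ,
$$
because the Poisson bracket of $r_j$ and $g$ is negligible. The other commutators are $O(h^{2j\fe})$. Thus \eqref{step} holds for $j+1$, with $G_{j+1}:=G_j+h^{j\fe}\zeta\hat v_j(0,\cdot)$.

By \eqref{weyl}, $\Op_h(r_j)e_I=O(h^\infty)$ for $I\in\cI_h$. So $W_je_I$ is a quasimode of $\tilde P$, with approximate eigenvalue $G_j(I)$ and error $O(h^{j\fe})$. It is microlocalized in $\T^2\times U_1$: indeed, a cutoff in $I$ which equals 1 near $\operatorname{supp}\zeta$ commutes with $W_j$ modulo $O(h^\infty)$. The Lie series also gives $W_j^*\Op_h(b)W_j=\Op_h(b)+O(h^\fe)$, and passing from $j$ to $j+1$ changes this operator by $O(h^{j\fe})$.

Finally, let $j=j(h)$ tend to infinity sufficiently slowly. Take $G_h:=G_{j(h)}$, and let $u_I$ be the normalization of $TW_{j(h)}e_I$.
\end{proof}

\section{Cardinality estimates}\label{sec.count}

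\begin{theorem}\label{separation}
For every $k$ there exist $N,D\in\N$ with the following property. Let $G$ be $(k,c)$-rigid on $U$, with $\|G\|_{C^D(U)}\leq C_0$. Let $U_1\Subset U$, $\kappa\in\R^2$ and $\mathcal L:=U_1\cap h(\Z^2+\kappa)$. Then, for $0<h<1$,
$$
\#\big\{x\in\mathcal L\ :\ \exists y\in\mathcal L\setminus\{x\}\ \text{with}\ |G(x)-G(y)|\leq h^N\big\}\leq Ch^{-2+\frac1{20}}\ ,
$$
where $C$ depends only on $k,c,C_0,U,U_1$.
\end{theorem}

This section is devoted to the proof. We take
$$
\sigma:=\frac1{100}\ ,\quad\mu:=\binom{d+3}{3}\ ,\quad N:=d\mu+3k+1\ ,\quad D:=100N+k+2\ .
$$
We may assume that $h$ is small. All implicit constants depend only on the quantities listed in the theorem.

Cover $\mathcal L$ by $O(h^{-1-\sigma})$ segments of length $h^\sigma$ lying on lattice lines parallel to $e$. Cover it also by $O(h^{-2\sigma})$ squares of side $h^\sigma$. Fix one segment and one square. We call \emph{solution} a pair $(x,y)$ of points of $\mathcal L$ which fulfills \eqref{coinc}, with $x$ in the segment and $y$ in the square. Since $1+3\sigma+\frac9{10}<2-\frac1{20}$, it is enough to prove that
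\begin{equation}\label{claim}
\text{the solutions involve only }O(h^{-9/10})\text{ points }x\ .
\end{equation}

If there is no solution there is nothing to prove. Otherwise fix one, $(x^*,y^*)$, and write $x=x^*+te$, $y=y^*+z$. Solutions become points $(t,z)\in h\Z^3$ with $|t|,|z_1|,|z_2|\leq h^\sigma$.

By (R1) we may assume $|\partial_2G(y^*)|\geq c/2$; the other case is symmetric. Near the origin, the equation $G(y^*+z)=G(x^*+te)$ defines a function $z_2=\phi(t,z_1)$ with bounded $C^D$ norm. Let $\tilde\phi$ be its Taylor polynomial of degree $D-1$ at the origin. On $\mathcal R:=[-2h^\sigma,2h^\sigma]^2$, the function $\phi-\tilde\phi$ and its derivatives up to order $k$ are $O(h^N)$. In particular, every solution fulfills
\begin{equation}\label{graph}
z_2=\tilde\phi(t,z_1)+O(h^N)\ .
\end{equation}

\subsection{The solutions lie on an algebraic surface}

The next lemma is the argument of \cite{BP}.

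\begin{lemma}\label{det}
There is a real polynomial $P(t,z)$ of degree at most $d$, with $\|P\|=1$, which vanishes at all the solutions.
\end{lemma}

\begin{proof}
There are $\mu$ monomials of degree at most $d$ in three variables. Take any $\mu$ solutions, and let $\Theta$ be the determinant of the values of these monomials at these points. The values of a monomial of degree $j$ belong to $h^j\Z$. Hence either $\Theta=0$ or $|\Theta|\geq h^{d\mu}$.

By \eqref{graph}, replacing $z_2$ by $\tilde\phi(t,z_1)$ changes $\Theta$ by $O(h^N)$. The monomials then become polynomials in $(t,z_1)$ with bounded degree and coefficients. By the Cauchy--Binet formula, the new determinant is a bounded linear combination of determinants formed with $\mu$ \emph{distinct} monomials in $(t,z_1)$. In two variables, at most $\mu/2$ monomials have degree at most $\sqrt\mu-2$. So each of these determinants is $O(h^{\sigma\mu(\sqrt\mu-2)/2})$.

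Since $\sqrt\mu\geq d^{3/2}/\sqrt6\geq400d$, the last exponent is larger than $d\mu+1$. Thus $\Theta=O(h^{d\mu+1})$, and $\Theta=0$. The matrix of the values of the monomials at all the solutions has therefore rank less than $\mu$, which is the statement.
\end{proof}

\subsection{The solutions lie near a few curves}

We use two standard facts. The first is Markov's inequality: if a polynomial of bounded degree is $O(\epsilon)$ on an interval of length $l$, then its $j$-th derivative is $O(\epsilon l^{-j})$ there.

The second is the cell decomposition and monotonicity theorem for semialgebraic families \cite[Chapter 3]{vdD}. Consider the zero set in $\mathcal R$ of a polynomial in $(t,z_1)$ of bounded degree, over those $t$ for which its fiber is finite. This set is a union of a bounded number of points and of graphs over open intervals. The intervals can be subdivided, a bounded number of times, so that any given semialgebraic function of bounded complexity on them is $C^2$, with monotone derivative. The bounds depend only on the degrees, not on the coefficients.

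\begin{lemma}\label{curves}
There are $O(1)$ bounded $C^2$ maps $\gamma_i$, defined on open intervals and with values in $\R^2$, such that both components of $\gamma_i'$ are monotone and the following holds. Apart from $O(1)$ values of $t$, each solution fulfills $z=\gamma_i(t)+O(h^3)$ for some $i$.
\end{lemma}

\begin{proof}
Write $P_t:=P(t,\cdot)$. One of the coefficients of $P_t$ is a polynomial in $t$ of norm one. By Markov's inequality, this polynomial is smaller than $h^d$ only on $O(1)$ intervals of length $O(h)$. So, after discarding $O(1)$ values of $t\in h\Z$, we have $\|P_t\|\geq h^d$.

Consider the polynomial
$$
\Psi(t,z_1):=P(t,z_1,\tilde\phi(t,z_1))\ .
$$
By \eqref{graph} and Lemma \ref{det}, $|\Psi|\leq C_1h^N$ at the solutions. For fixed $t$, the map $z_1\mapsto y^*+(z_1,\phi(t,z_1))$ parametrizes a level curve of $G$. Along it, $Y_G=-\partial_2G\,\frac{d}{dz_1}$. Thus (R1) and the estimate of $\phi-\tilde\phi$ give, for the remaining $t$,
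\begin{equation}\label{below}
\max_{0\leq j\leq k}|\partial_{z_1}^j\Psi(t,z_1)|\geq c'h^d\ ,\quad|z_1|\leq2h^\sigma\ .
\end{equation}

Let $(t,z)$ be a solution. If $|\Psi(t,\cdot)|\leq2C_1h^N$ on $[z_1,z_1+h^3]$, Markov's inequality bounds the left side of \eqref{below} by $O(h^{N-3k})$. This is impossible, because $N-3k>d$. So the interval contains a zero of
$$
\Psi(t,\cdot)^2-4C_1^2h^{2N}\ .
$$
This polynomial is negative at $z_1$, so it has finitely many zeros.

Apply the cell decomposition to its zero set. We obtain $O(1)$ exceptional values of $t$ and $O(1)$ functions $\eta_i(t)$. Put $\gamma_i(t):=(\eta_i(t),\tilde\phi(t,\eta_i(t)))$, and subdivide the domains so as to have the required regularity and monotonicity. The conclusion follows from \eqref{graph}.
\end{proof}

\subsection{Collinear solutions}

\begin{lemma}\label{line}
A segment of length $O(h^{1/2})$ in the $(t,z)$ space contains at most $k$ solutions.
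\end{lemma}

\begin{proof}
Assume that it contains $k+1$ solutions. Let $(x,y)$ be one of them, and let $(\tau,w)$ be a unit vector parallel to the segment. Put
$$
\Phi(s):=G(x+s\tau e)-G(y+sw)\ ,\qquad\delta:=|x-y|+|w-\tau e|\ .
$$
Since $x\neq y$, we have $\delta\geq h$. Since $U$ is convex, the mean value theorem gives $|\Phi^{(k+1)}|\leq C\delta$ along the segment.

One has $|\Phi|\leq h^N$ at $k+1$ values of $s$, whose mutual distances are at least $h$. Let $\pi$ be the polynomial of degree at most $k$ which interpolates $\Phi$ at these points. Its derivatives are $O(h^{N-k})$. The function $\Phi-\pi$ has $k+1$ zeros, so by Rolle's theorem each of its derivatives of order $j\leq k$ vanishes somewhere on the segment. These derivatives are therefore $O(h^{1/2}\delta)$. Now (R2) gives
$$
c\delta\leq Ch^{N-k}+Ch^{1/2}\delta\ ,
$$
which contradicts $\delta\geq h$ for small $h$.
\end{proof}

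The last step follows Jarn\'ik's argument \cite{Jar} for lattice points on convex curves.

\begin{proof}[Proof of \eqref{claim}]
Fix one of the maps $\gamma=\gamma_i$, and consider the solutions with $z=\gamma(t)+O(h^3)$. For each $t$ there is at most one of them.

Discard the values of $t$ at distance less than $h^{1/10}$ from the endpoints of the domain of $\gamma$. They are $O(h^{-9/10})$ in number. Since $\gamma$ is bounded and its derivative has monotone components, on the remaining interval both $|\gamma'|$ and the total variation of $\gamma'$ are $O(h^{-1/10})$.

Divide this interval into $O(h^{-3/4})$ blocks of length at most $h^{3/4}$. The oscillation of $\gamma'$ exceeds $h^{1/2}/4$ on at most $O(h^{-3/5})$ blocks. We discard these too; they contain $O(h^{-3/5-1/4})$ values of $t$.

Consider one of the other blocks, and two solutions $(t,z)$, $(t',z')$ in it. The slope $(z'-z)/(t'-t)$ equals an average of $\gamma'$ over a part of the block, up to $O(h^2)$. So any two such slopes differ by less than $h^{1/2}$. On the other hand, their components are fractions with denominator at most $h^{-1/4}$, and two different fractions of this kind differ by at least $h^{1/2}$. Hence all the slopes coincide.

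The solutions in the block are thus collinear, and they lie on a segment of length $O(h^{3/4-1/10})$. By Lemma \ref{line} there are at most $k$ of them. These blocks contribute $O(h^{-3/4})$ values of $t$ in total. This proves \eqref{claim}, and Theorem \ref{separation}.
\end{proof}

\section{Spectral results}

Consider the setting of Section \ref{sec.nf}. Assume that all the functions close enough to $K$ in $C^{k+2}(U)$ are $(k,c)$-rigid. Then Theorem \ref{separation} applies to $G_h$ for small $h$; we denote its exponent by $N_0$. We obtain sets $\cI_h'\subset\cI_h$ such that
\begin{equation}\label{good}
\#(\cI_h\setminus\cI_h')=O(h^{-2+1/20})
\end{equation}
and such that the \emph{windows}
$$
\Omega_I:=\big[G_h(I)-\tfrac12h^{N_0},\,G_h(I)+\tfrac12h^{N_0}\big]\ ,\quad I\in\cI'_h\ ,
$$
are pairwise disjoint. Let $\Pi_I$ be the spectral projector of $P_h$ on $\Omega_I$. By \eqref{quasi} and the spectral theorem,
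\begin{equation}\label{proj}
\|u_I-\Pi_Iu_I\|=O(h^\infty)\ .
\end{equation}

\subsection{Anharmonic oscillators}

We use the KAM theorem in the following form.

\begin{theorem}[P\"oschel \cite{Pos}]\label{kam}
For every $k$ there exists $s=s(k)$ with the following property. Let $F$ be analytic near a closed disc $B\subset\R^2$, and let $\nabla F$ be a diffeomorphism there. Let $\gamma>0$ be small enough, and let $R\in C^\infty(\T^2\times B)$ fulfill $\|R\|_{C^s}\leq\gamma^s$. Then there exist a smooth exact symplectic diffeomorphism $\chi$ of $\T^2\times B$, a smooth function $K$ and a compact set $\cK$ in the interior of $B$ such that
\begin{itemize}
\item[(1)] $(F+R)\circ\chi=K$ on $\T^2\times\cK$, and $|\nabla K\cdot n|\geq\gamma|n|^{-2}$ on $\cK$ for $n\in\Z^2\setminus\{0\}$;
\item[(2)] $|B\setminus\cK|\leq C\gamma$, with $C$ depending only on $F$ and $B$;
\item[(3)] $\|\chi-{\rm id}\|_{C^k}+\|K-F\|_{C^k}\leq\gamma$;
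\item[(4)] near $\partial B$ the generating function of $\chi$ is trivial and $K=F$.
\end{itemize}
\end{theorem}

This is a weakened version of \cite[Theorem A and its corollaries]{Pos}. Property (4) is obtained by cutting off the generating function and $K-F$ at a distance of order $\gamma$ from $\partial B$, which only requires a larger $s$. By removing a null set from $\cK$ we can always ensure Definition \ref{family}(ii).

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal A$ be the area of $\{I\in\Pi:F(I)\leq1\}$, and let $\eta'>0$ be small compared with $\eta$.

\emph{The KAM family.} The curve $\Gamma$ is analytic and is not a line. So the Hessian of the homogeneous function $F$ is nondegenerate outside a discrete set of rays. Choose finitely many disjoint closed discs in $\Pi\cap\{F<1\}$, on each of which $\nabla F$ is a diffeomorphism, with total area larger than $(1-\eta'/3)\mathcal A$. Apply Corollary \ref{anrigid} and Lemma \ref{criterion} to their convex hull, obtaining $k$, $c$ and $U\Subset\Pi$.

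On each disc apply Theorem \ref{kam}, with $k+2$ in place of $k$ and $R=Q\circ\chi_0$. Outside the discs extend $\chi$ by the identity and $K$ by $F$, and compose $\chi$ with $\chi_0$. Taking first $\gamma$ and then $\varepsilon$ small, we get a KAM family for $p$ with the following properties. Its image lies in $\{L>0\}$; one has $|\cK|\geq(1-\eta'/2)\mathcal A$; on $\cK$ the function $K$ takes values in a compact subset of $(0,1)$; and all the functions close enough to $K$ are $(k,c)$-rigid. None of these choices depends on $V$.

\emph{Rescaling.} Let $E$ be large and $h:=E^{-(\ell+1)/2\ell}$. The change of variables $x=E^{1/2\ell}y$ transforms $E^{-1}H$ into
$$
P_h=-\frac{h^2}2\Delta+\frac{\|y\|^{2\ell}}{2\ell}+Q(y)+h^\fe v_h(y)\ ,\qquad\fe:=\min\Big\{1,\frac{2\ell-m}{\ell+1}\Big\}\ .
$$
By \eqref{V}, $v_h$ is bounded in $C^\infty(\R^2\setminus\{0\})$. Since $L>0$ implies $y\neq0$, Lemma \ref{nf} applies. By \eqref{number} and \eqref{good}, for small $h$ there are at least $(1-\eta')\mathcal Ah^{-2}$ disjoint windows, all contained in a fixed compact subset of $(0,1)$.

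\emph{Counting.} The volume of $\{h_0\leq1\}$ is $2(2\pi)^2\mathcal A$. By Weyl's law, if $\varepsilon$ is small enough, then for small $h$ the operator $P_h$ has at most $(2+\eta')\mathcal Ah^{-2}$ eigenvalues smaller than 1.

Since $P_h$ is real, $\overline{u_I}$ also fulfills \eqref{quasi} and \eqref{proj}. It is microlocalized in $\{L<0\}$, so it is orthogonal to $u_I$ up to $O(h^\infty)$. Therefore each window contains at least two eigenvalues. It follows that at most $3\eta'\mathcal Ah^{-2}$ windows contain more than two. Thus at least $(1-4\eta')\mathcal Ah^{-2}$ windows contain exactly two eigenvalues, and at most $9\eta'\mathcal Ah^{-2}$ eigenvalues smaller than 1 lie outside these windows.

\emph{Windows with two eigenvalues.} In such a window the range of $\Pi_I$ has dimension two. By \eqref{proj}, it coincides with the span of $u_I$ and $\overline{u_I}$ up to $O(h^\infty)$. By \eqref{quasi}, both eigenvalues equal $G_h(I)+O(h^\infty)$. So they are at distance at least $h^{N_0}/3$ from the rest of the spectrum of $P_h$. Since the corresponding eigenvalues of $H$ are of order $E$, this gives items 1 and 2. Here $\Lambda_j$ is obtained by taking a point $I'\in\cK$ with $|I-I'|\leq h$, and dilating $\Lambda_{I'}$ to the energy level $\{p=1\}$.

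For item 3, write $\psi_i=au_I+a'\overline{u_I}+O(h^\infty)$. Then $|a|^2+|a'|^2=1+O(h^\infty)$, and $|a|=|a'|+O(h^\infty)$ if $\psi_i$ is real. The cross terms in $\cW_i(b)$ are $O(h^\infty)$, since the two quasimodes have disjoint microsupports. The diagonal terms are given by \eqref{meas}, together with $\lambda_i/E=K(I')+o(1)$.

\emph{Conclusion.} Let $J$ be the union of the pairs obtained for $E=2^n$, $n$ large. By item 1, two such pairs are equal or disjoint. By Weyl's law, the numbers of eigenvalues below $2^n$ and below $2^{n-1}$ have bounded ratio. So $J$ has lower density at least $1-C\eta'$, with $C$ depending only on $\ell$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lower}]
If $Q=0$, Theorem \ref{main} applies with $\eta=1/n$ for every $n$, and gives sets $J_n$. Fix a sequence of test functions dense in $C_c^\infty(\R^4)$. Take the pairs of $J_n$ contained in $[M_n,M_{n+1})$. Here $M_n$ is chosen so large that $M_n\geq nM_{n-1}$ and that, from $M_n$ on, the following hold: $J_n$ misses at most a fraction $2/n$ of each initial segment of $\N$; the errors in items 1 and 2 are smaller than $\lambda_j^{-n}$; the errors in item 3 are smaller than $1/n$ for the first $n$ test functions. The union of these pairs has the required properties.
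\end{proof}

\subsection{Surfaces}

\begin{proof}[Proof of Theorem \ref{surf}]
Let $I^0\in\cK^*$. By Lemmas \ref{georigid} and \ref{criterion}, we can replace $U$ by a small convex neighborhood of $I^0$ on which all the functions close to $K$ are rigid. Replace $\cK$ by the closure of its intersection with a smaller open disc centered at $I^0$. We still have a KAM family. Countably many such discs cover $\cK^*$, so it is enough to prove both statements for this family.

Take $P_h=-h^2\Delta_g$, $\fe=1$, and let $h$ run over the negative powers of 2. The windows lie in a fixed compact subset of $(0,\infty)$. By Weyl's law, they contain at most $C_2h^{-2}$ eigenvalues in total. For $M\in\N$, let $\cI_h(M)$ be the set of the $I\in\cI_h'$ whose window contains at most $M$ eigenvalues. Since the windows are disjoint, \eqref{good} gives
\begin{equation}\label{M}
\#(\cI_h\setminus\cI_h(M))\leq\Big(\frac{C_2}M+o(1)\Big)h^{-2}\ .
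\end{equation}
By \eqref{proj}, for $I\in\cI_h(M)$ and $h$ small there is an index $j=j(h,I)$, with eigenvalue in $\Omega_I$, such that
\begin{equation}\label{overlap}
|\langle\psi_j,u_I\rangle|^2\geq\frac1{2M}\ .
\end{equation}

Consider a sequence $h\to0$ and points $I_h\in\cI_h(M)$ converging to $I^*\in\cK$. Assume that $\psi_{j(h,I_h)}$ has a semiclassical measure $\nu$. Let $b\in C^\infty(S^*X)$, $0\leq b\leq1$, be equal to 1 near $\Lambda_{I^*}$. By \eqref{meas}, $\|(1-\Op(b)^*)u_{I_h}\|\to0$. Together with \eqref{overlap}, this gives
$$
\int b^2\,d\nu=\lim\|\Op(b)\psi_j\|^2\geq\frac1{2M}\ .
$$
Shrinking the support of $b$, we obtain
\begin{equation}\label{mass}
\nu(\Lambda_{I^*})\geq\frac1{2M}\ .
\end{equation}

To prove item 1, fix $M>2C_2/|\cK|$, and let $J$ be the set of all the indices $j(h,I)$. For each small $h$, by \eqref{number} and \eqref{M}, we have at least $|\cK|h^{-2}/3$ different indices, all of size $O(h^{-2})$. So $J$ has positive lower density. Given a subsequence of $J$ with a semiclassical measure, we extract a further subsequence along which $I_h$ converges, and apply \eqref{mass}. A set of density one has infinite intersection with $J$, and a torus has Liouville measure zero. Hence the basis is not quantum ergodic.

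To prove item 2, let $\cK_M$ be the closed set of all the limits $I^*$ as above. Let $\cC\sub\cK\setminus\cK_M$ be compact. For small $h$, the lattice points at distance at most $h$ from $\cC$ belong to $\cI_h\setminus\cI_h(M)$. Their number is at least $|\cC|h^{-2}$. So \eqref{M} gives $|\cK\setminus\cK_M|\leq C_2/M$. Thus almost every point of $\cK$ belongs to some $\cK_M$, and \eqref{mass} concludes the proof.
\end{proof}

Corollary \ref{open} is proved in Appendix \ref{app.b}.

\appendix

\section{Proof of Lemma \ref{transc}}\label{app.a}

\emph{The power series of $f$.} Put $u(s):=2s-s^{\ell+1}/\ell$, and let $s_1:=(2\ell)^{1/\ell}$ be its positive zero. In \eqref{f} substitute $s=r^2$. For small $L$, deform the path of integration into a fixed contour surrounding $[0,s_1]$ and no other zero of $u$, as in \cite[Appendix A]{BLR}. The residue at $s=0$ gives a linear term:
$$
f(L)=-\frac L2+\frac1{4\pi}\oint\sqrt{u(s)-L^2}\,\frac{ds}s=-\frac L2+\sum_{n\geq0}c_nL^{2n}\ .
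$$
The contour is clockwise, and the root is positive on the upper side of the cut.

For $\alpha>0$ one has
$$
\int_0^{s_1}u^\alpha\,\frac{ds}s=\frac{(2s_1)^\alpha}\ell\,\frac{\Gamma(\alpha/\ell)\Gamma(\alpha+1)}{\Gamma(\alpha+1+\alpha/\ell)}\ ,
$$
where, in the formulas of this appendix, $\Gamma(\cdot)$ is Euler's function. For $\alpha=\frac12-n$, the integral $\oint u^\alpha ds/s$ is twice the finite part of the left side, that is, twice the analytic continuation of the right side. Expand the square root by the binomial series and use the reflection formula. With $\nu:=n-\frac12$ one gets
\begin{equation}\label{cn}
c_n=\frac{(2s_1)^{-\nu}}{4\ell\sqrt\pi}\,\cot\Big(\frac{\pi\nu}\ell\Big)\,\frac{\Gamma(\nu+\nu/\ell)}{n!\,\Gamma(1+\nu/\ell)}\ .
\end{equation}
The sequence $\omega_n:=\cot(\pi\nu/\ell)$ is finite and has period $\ell$. Since $\ell\geq2$, one has $\omega_1\neq0$. Stirling's formula gives
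$$
c_n=C\,L_0^{-2n}\,n^{-2}\big(\omega_n+O(1/n)\big)\ ,\quad C>0\ .
$$
So the series has radius of convergence $L_0$, and it represents $f$ on the whole interval $(0,L_0)$.

\emph{A logarithmic singularity.} Write $\omega_n=\sum_{\zeta^\ell=1}\hat\omega_\zeta\zeta^n$. For $|L|<L_0$ we have
$$
Lf'(L)=-2C\sum_{\zeta^\ell=1}\hat\omega_\zeta\log\big(1-\zeta L^2/L_0^2\big)+O(1)\ .
$$
Some $\hat\omega_\zeta$ is different from zero. So there is a point $L_1$, with $|L_1|=L_0$, such that $f$ has a finite limit at $L_1$ and
\begin{equation}\label{log}
f'(L)\sim C'\log|L-L_1|\ ,\quad C'\neq0\ ,
\end{equation}
as $L\to L_1$ along the radius. An algebraic function has a Puiseux expansion at every point, so it cannot behave in this way. Thus $f$ is not algebraic, which is the first statement.

\emph{The other branches of $f$.} By \eqref{cn}, on each residue class modulo $\ell$ on which $\omega_n\neq0$, the ratio $c_{n+\ell}/c_n$ is a rational function of $n$. Its zeros and poles are rational, and its limit at infinity is $L_0^{-2\ell}$. Hence $f+L/2$ is a finite sum of powers of $L$ times generalized hypergeometric series in $(L/L_0)^{2\ell}$ with rational parameters. These series solve Fuchsian equations with rational exponents.

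It follows that $f$ can be continued along every path avoiding a finite set $\Sigma$. Moreover, near any point $L_*$, each branch of $f'$ is a finite sum of terms $(L-L_*)^\rho\log^j(L-L_*)$ times holomorphic functions, with $\rho\in\mathbb Q$ and $j\geq0$. In particular, for every constant $a$ and every branch of $f'$, as $L\to L_*$ with a limiting direction, one has
\begin{equation}\label{nilsson}
f'(L)-a\sim C''(L-L_*)^\rho\log^j(L-L_*)\ ,\quad C''\neq0\ ,\quad\rho\in\mathbb Q\ ,\quad j\geq0\ .
\end{equation}

\emph{Linear symmetries.} Suppose that an invertible linear map sends an arc of the curve $\{F=1\}$ to another such arc. Then, for $L$ in a subinterval of $(0,L_0)$,
\begin{equation}\label{sym}
\tilde L=\alpha L+\beta f(L)\ ,\qquad f(\tilde L)=\gamma L+\delta f(L)\ ,\qquad\alpha\delta-\beta\gamma\neq0\ ,
\end{equation}
with $\tilde L\in(0,L_0)$.

Assume $\beta\neq0$. Continue \eqref{sym} along a path in $|L|<L_0$ which ends at $L_1$ along the radius. By \eqref{log}, $\tilde L$ tends to a finite limit $L_*$, and
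$$
\tilde L-L_*\sim\beta C'(L-L_1)\log|L-L_1|\ .
$$
So $\tilde L$ approaches $L_*$ with a limiting direction, and it avoids $\Sigma$ on the last part of the path. Since $\tilde L$ is a nonconstant holomorphic function of $L$, we can choose the rest of the path so that $\tilde L$ avoids $\Sigma$ there too. Differentiating \eqref{sym}, we find that the resulting branch of $f'$ fulfills
$$
f'(\tilde L)-\frac\delta\beta=\frac{\beta\gamma-\alpha\delta}{\beta(\alpha+\beta f'(L))}\sim\frac{C'''}{\log|\tilde L-L_*|}\ ,\quad C'''\neq0\ .
$$
This contradicts \eqref{nilsson}.

Therefore $\beta=0$, $\alpha>0$, $\delta\neq0$, and $f(\alpha L)=\gamma L+\delta f(L)$. This identity extends along the real axis to a neighborhood of $0$. Comparing the radii of convergence gives $\alpha=1$. Since $f$ is not linear, $\delta=1$ and $\gamma=0$. \qed

\section{Proof of Corollary \ref{open}}\label{app.b}

Let $k_0$ be as after Definition \ref{nonar}. Take $s=s(k_0)$ from Theorem \ref{kam}, and fix $r>3s+k_0$.

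Consider an elliptic closed geodesic of length $2\pi l$, and assume that the eigenvalues of its linearized Poincar\'e map are not roots of unity of order at most $2r+2$. We recall the Birkhoff normal form near such an orbit (see \cite{Gui}). There are exact symplectic coordinates $(\theta_1,I_1,y,\eta)$ in which
$$
p=F(I_1,I_2)+O(I_2^r)\ ,\qquad I_2:=\frac{y^2+\eta^2}2\ ,
$$
with a smooth remainder. The function $F$ is analytic near $(l,0)$ and homogeneous of degree two. Its level curve through $(l,0)$ is a graph $I_1=l-\beta(I_2)$, with $\beta(0)=0$. Up to the order considered, $2\pi\beta'(I_2)$ is the rotation angle in the Birkhoff normal form of the Poincar\'e map. Call the geodesic \emph{good} if this curve is nonarithmetic at $(l,0)$.

\emph{Having a good geodesic is an open dense condition in $\mathcal E$.} It is open because the geodesic, its length and the jets of its Poincar\'e map depend continuously on the metric.

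For fixed $l$, the three quantities in Definition \ref{nonar} are rational functions of the Taylor coefficients of $\beta$. None of them is identically zero. Indeed, $q$ can be prescribed arbitrarily by solving $\Gamma''=-q\Gamma$. The Wronskian is nonzero at a generic point of any transcendental analytic curve, and a linear map takes this point to $(l,0)$. So the conditions defining a good geodesic hold on an open dense, conjugation invariant set of elliptic jets of area preserving maps.

By the theorem of Klingenberg and Takens \cite{KT}, the jet of the Poincar\'e map of a given closed geodesic can be moved into any open dense invariant set of jets by a $C^\infty$-small perturbation of the metric which preserves the geodesic and its length. This proves the density.

\emph{A good geodesic gives a KAM family with $\cK^*\neq\emptyset$.} Since $q\neq0$, the Hessian of $F$ is nondegenerate at $(l,0)$. Let $B$ be a closed disc centered at this point, so small that $\nabla F$ is a diffeomorphism on it and the level curves of $F$ are nonarithmetic at all its points.

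Pass to symplectic polar coordinates $(\theta_2,I_2)$ in the $(y,\eta)$ plane. For small $\delta$, multiply $p-F$ by a cutoff which is supported in $\delta\leq I_2\leq6\delta$ and equals 1 for $2\delta\leq I_2\leq5\delta$. The result is a function $R$ on $\T^2\times B$ with $\|R\|_{C^s}=O(\delta^{r-s})$. Since $r>3s$, Theorem \ref{kam} applies with $\gamma=\delta^2$.

Restrict $\chi$ and $K$ to the convex set $U:=\operatorname{int}B\cap\{3\delta<I_2<4\delta\}$. Since $\chi$ moves points by at most $\delta^2$, one has $F+R=p$ on the image of $\T^2\times U$. The area of $U$ is of order $\delta$, while $|B\setminus\cK|=O(\delta^2)$. So $\cK\cap U$ contains a nonempty compact set fulfilling Definition \ref{family}(ii), and we obtain a KAM family for $p$. Finally, $\|K-F\|_{C^{k_0}}\leq\delta^2$. Hence for small $\delta$ the level curves of $K$ are nonarithmetic at all the points of the family, and Theorem \ref{surf} applies. \qed

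\end{document}
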